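\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\e}{\epsilon}
\newcommand{\Dec}{\textup{Dec}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Lossless decoupling for AD-regular sets]{Lossless decoupling for AD-regular sets on the parabola}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that AD-regular collections of arcs of dimension $\alpha<1$ on the parabola decouple in $L^p$ with a constant independent of the scale, for $p=2+\frac4\alpha$ and slightly beyond. Demeter and Fu conjectured the inequality at $p=2+\frac4\alpha$ with an $R^\e$ loss. We deduce the result from a criterion for arbitrary sets of frequencies. It involves only one-dimensional exponential sums, and it is necessary up to the endpoint.
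\end{abstract}

\maketitle

\section{Introduction}

We first recall the setting of Demeter and Fu \cite{DF}.

\begin{definition}
Let $\alpha\in(0,1]$ and $R,C_{AD}\ge1$. A family $\I$ of pairwise disjoint intervals of length $R^{-1}$ in $[-1,1]$ is $(\alpha,R,C_{AD})$-AD regular if
$$C_{AD}^{-1}(|J|R)^\alpha\le\#\{I\in\I:\;I\subset J\}\le C_{AD}(|J|R)^\alpha$$
whenever $J$ is an interval centered in $\cup_{I\in\I}I$ with $2/R\le|J|\le4$.
\end{definition}

Given pairwise disjoint intervals $I\in\I$ of length $R^{-1/2}$, let $\Theta(\I)$ consist of the caps
$$\theta=\{(\xi,\xi^2+v):\;\xi\in I,\;|v|\le1/R\}.$$
Put $\widehat{F_\theta}=\widehat F1_\theta$, and let $\Dec_p(\I)$ be the best constant in
$$\|F\|_{L^p(\R^2)}\le\Dec_p(\I)\Big(\sum_{\theta\in\Theta(\I)}\|F_\theta\|^2_{L^p(\R^2)}\Big)^{1/2}$$
for $F\in L^2(\R^2)$ with spectrum in the union of the caps.

Bourgain and Demeter \cite{BD} proved that $\Dec_p(\I)\lesssim_\e R^\e(\#\I)^{\frac12-\frac3p}$ for $p\ge6$ and any $\I$. The main theorem of \cite{DF} improves this to
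\begin{equation}\label{eq:DF}
\Dec_p(\I)\lesssim_{\e,C_{AD},p,\alpha}R^\e(\#\I)^{\frac12-\frac3p-c_{p,\alpha}},\qquad p>6,
\end{equation}
with some $c_{p,\alpha}>0$, when $\I$ is AD regular and $\alpha<1$. It is conjectured there that the optimal value is
\begin{equation}\label{eq:conj}
c_{p,\alpha}=\min\Big(\frac12-\frac3p,\frac{2(1-\alpha)}{p\alpha}\Big),
\end{equation}
that is, $\Dec_p(\I)\lesssim_\e R^\e$ at $p=2+\frac4\alpha$. We prove this with no loss at all, and in a larger range.

\begin{theorem}\label{thm:main}
For each $\alpha\in(0,1)$ and $C_{AD}\ge1$ there is $p_*=p_*(\alpha,C_{AD})>2+\frac4\alpha$ with the following property. For each $R\ge1$ and each $(\alpha,R^{1/2},C_{AD})$-AD regular collection $\I$,
$$\Dec_p(\I)\lesssim_{\alpha,C_{AD}}\begin{cases}1,&2\le p\le p_*,\\(\#\I)^{\frac12-\frac{p_*}{2p}},&p_*\le p\le\infty.\end{cases}$$
\end{theorem}

In particular, \eqref{eq:DF} holds with the exponent \eqref{eq:conj} and with $\e=0$. No exponent larger than $2+\frac4\alpha$ works for all $C_{AD}$, see Proposition \ref{prop:sharp}. The assumption $\alpha<1$ is needed, since for the full parabola Bourgain's example \cite{B93} forces a factor $(\log R)^{1/6}$ at $p=6$. Du has recently shown that this factor is the true one \cite{Du2}, and that the full parabola decouples without loss when $p<6$ \cite{Du1}.

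Regularity enters our proof only through an estimate on the line. The result behind Theorem \ref{thm:main} concerns arbitrary sets. We write $e(x)=e^{2\pi ix}$.

\begin{definition}
Let $E\subset[-1,1]$. Let $\Dec_p(E)$ be the supremum of $\Dec_p(\I)$ over all $R\ge1$ and all collections $\I$ of pairwise disjoint $R^{-1/2}$-intervals with centers in $E$.

For $L\ge1$, let $\Lambda_p(E,L)$ be the best constant in
$$\Big(r\int_0^{1/r}\Big|\sum_{\zeta\in Z}a_\zeta e(\zeta x)\Big|^pdx\Big)^{1/p}\le\Lambda_p(E,L)\|a\|_{\ell^2},$$
where $r>0$ is arbitrary and $Z\subset E$ is any $r$-separated set of diameter at most $Lr$.
\end{definition}

\begin{theorem}[One-dimensional criterion]\label{thm:crit}
Let $6\le p<\infty$ and $E\subset[-1,1]$.

(a) If there are $A,\eta>0$ such that $\Lambda_p(E,L)^p\le AL^{2-\eta}$ for all $L\ge1$, then
$$\Dec_p(E)\lesssim_{p,\eta,A}1.$$

(b) Conversely, $\Lambda_p(E,L)^p\lesssim_pL^2\,\Dec_p(E)^p$ for all $L\ge1$.
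\end{theorem}

Since $\Lambda_2(E,L)\lesssim1$, H\"older's inequality shows that the bound $\Lambda_p(E,L)^p\lesssim L^2$ implies the hypothesis of (a) at each exponent in $[6,p)$. Thus Theorem \ref{thm:crit} determines, for every $E$, the range of $p\ge6$ in which lossless decoupling holds, except for its endpoint. We do not decide this endpoint for an individual set. The example $E=[-1,1]$, $p=6$ shows that (a) can fail when $\eta=0$.

Decoupling on the parabola was first related to decoupling on the line in \cite{CDGJLM}. For arithmetic Cantor sets, that paper bounds the planar exponent in $L^{3p}$ by the one-dimensional exponent in $L^p$. Theorem \ref{thm:crit} compares the two problems at the same $p$, and tolerates a power loss on the line. We also mention the square function estimate of Altaf and Maldague \cite{AM}. It holds in $L^{2+2/\alpha}$, with an $R^\e$ loss, for directions of Assouad dimension $\alpha\ge\frac12$.
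\medskip

Unlike \cite{DF} and \cite{AM}, we use no Szemer\'edi--Trotter-type estimate. For an arc $\tau$, we extend $|F_\tau(\cdot,t)|^2$ harmonically to the upper half-plane. As $t$ varies, the extension travels with a velocity given by $\tau$. We average the logarithms of these extensions over a deep binary tree of arcs. By martingale orthogonality, at a typical vertex the two children have almost the same average. But two nonconstant profiles moving with different velocities can only agree for a short time. This rigidity (Lemma \ref{lem:rigid}) takes the place of the bilinear Kakeya inequality. It was suggested by the commutator argument in the high entropy method of Einsiedler and Katok \cite{EK}.

We use rigidity twice. In Section \ref{sec:4} it gives a lossless inequality for families of arcs, of arbitrary lengths, that branch slowly. In Section \ref{sec:5} it gives an inequality with a small power loss, by a comparison of the scales $R$ and $R^2$ in the spirit of \cite{BD}. Both sections use a broad--narrow reduction of Bourgain--Guth type \cite{BG}. Both produce, up to a harmless term, an $\ell^s$ sum with $s>2$ in place of the $\ell^2$ sum. In Section \ref{sec:6} we alternate the two inequalities, and the gain from $s>2$ pays for all the losses.

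\section{An application to Cantor sets}\label{sec:2}

We begin with two ways of testing a decoupling inequality.

\begin{lemma}\label{lem:test}
Let $r\le1$, $L\ge1$, and let $Z\subset[-1,1]$ be $r$-separated, with diameter at most $Lr$. Let $\I$ consist of the half-open intervals of length $r$ centered in $Z$. Then
\begin{align}
\lim_{T\to\infty}\frac1{T^2}\int_{[0,T]^2}\Big|\sum_{\zeta\in Z}a_\zeta e(\zeta x+\zeta^2t)\Big|^pdxdt&\le\Dec_p(\I)^p\|a\|_2^p,\label{eq:test1}\\
r\int_0^{1/r}\Big|\sum_{\zeta\in Z}a_\zeta e(\zeta x)\Big|^pdx&\lesssim_pL^2\,\Dec_p(\I)^p\|a\|_2^p.\label{eq:test2}
\end{align}
\end{lemma}

\begin{proof}
Let $\phi$ be a Schwartz function on $\R^2$ with spectrum in $B(0,\frac1{10})$ and with $|\phi|\ge1$ on $[0,1]^2$. For \eqref{eq:test1}, multiply the sum by $\phi(\cdot/T)$, decouple, and let $T\to\infty$. For \eqref{eq:test2}, take
$$F(x,t)=\sum_\zeta a_\zeta e(\zeta x+\zeta^2t)\phi(r(x+2\zeta t),r^2t).$$
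Decoupling gives $\|F\|_p^p\lesssim r^{-3}\Dec_p(\I)^p\|a\|_2^p$. Fix $\zeta_0\in Z$. On each line with direction $(-2\zeta_0,1)$, the spectrum of $F$ lies in an interval of length $O(L^2r^2)$. By Bernstein's inequality, $\|F(\cdot,0)\|_p^p\lesssim L^2r^2\|F\|_p^p$.
\end{proof}

Theorem \ref{thm:crit}(b) follows from \eqref{eq:test2}, since $Z$ has at most two points when $r>1$. From \eqref{eq:test1} we get $\Lambda(p)$ sets of lattice points on the parabola with $p>6$.

\begin{theorem}\label{thm:cantor}
Let $\mathbb D\subset\{0,\ldots,n-1\}$ have $k$ elements, $2\le k<n$. Let $\alpha=\frac{\log k}{\log n}$ and $A_i=\{\sum_{j=0}^{i-1}d_jn^j:\;d_j\in\mathbb D\}$. There is $p>2+\frac4\alpha$ such that, uniformly in $i$,
$$\Big\|\sum_{m\in A_i}a_me(mx+m^2t)\Big\|_{L^p([0,1]^2)}\lesssim_n\|a\|_2.$$
\end{theorem}

\begin{proof}
The intervals $n^{-i}[m,m+1)$, $m\in A_i$, form an $(\alpha,n^i,C_{AD})$-AD regular collection with $C_{AD}\lesssim_n1$, see \cite[Section 2]{DF}. Combine Theorem \ref{thm:main} with \eqref{eq:test1}, whose left side is unchanged by affine maps of $Z$.
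\end{proof}

For instance, let $A$ be any finite set of nonnegative integers with base $4$ digits in $\{0,1\}$. Then the system
$$m_1+\ldots+m_5=m_6+\ldots+m_{10},\qquad m_1^2+\ldots+m_5^2=m_6^2+\ldots+m_{10}^2$$
has $O((\#A)^5)$ solutions in $A$, with an absolute constant.

Alphabets in arithmetic progression were used in \cite{DF} to bound $c_{p,\alpha}$ from above for even $p$. The same example works for all $p$ and $\alpha$.

\begin{proposition}\label{prop:sharp}
Let $\alpha\in(0,1)$, $p>2+\frac4\alpha$ and $\varkappa<\frac12-\frac1p-\frac2{p\alpha}$. For some $C_{AD}$ and arbitrarily large $R$, there are $(\alpha,R^{1/2},C_{AD})$-AD regular collections with $\Dec_p(\I)\gtrsim(\#\I)^\varkappa$.
\end{proposition}

\begin{proof}
Let $k$ be large, $b=k^{1/\alpha}$, and $Z=\{\sum_{j=1}^id_jb^{-j}:\;d_j\in\{0,\ldots,k-1\}\}$. The intervals of length $b^{-i}$ centered in $Z$ form an AD regular collection $\I$ with $C_{AD}\lesssim k^2$. By the pigeonhole principle, the set of $|x|\le b^i$ such that $\dist(b^{-j}x,\Z)\le\frac1{20k}$ for all $1\le j\le i$ has measure at least $(20k)^{-i}b^i$. On this set $|\sum_{\zeta\in Z}e(\zeta x)|\ge(k/2)^i$, since the sum factors over the digits. Now \eqref{eq:test2} gives $\Dec_p(\I)\gtrsim(ck^{\frac12-\frac1p-\frac2{p\alpha}})^i$ with an absolute $c>0$.
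\end{proof}

\begin{remark}
If $\alpha<\frac12$, the constant in Theorem \ref{thm:main} at $p=2+\frac4\alpha>10$ is not bounded by any power of $C_{AD}$. To see this, fix $i$ in the example above. We have $|\sum_Ze(\zeta x+\zeta^2t)|\ge k^i/2$ if each $b^{-j}x$, $j\le i$, is within $c_i/k$ of $\Z$ and each $b^{-j}t$, $j\le2i$, is within $c_i/k^2$ of $\Z$. Such $(x,t)$ have density $\gtrsim_ik^{-5i}$, so $\Dec_p(\I)\gtrsim_ik^{i(\frac12-\frac5p)}$ by \eqref{eq:test1}. Now let $k\to\infty$, and recall that $i$ was arbitrary.
\end{remark}

\section{Preliminaries for the proof of Theorem \ref{thm:crit}}\label{sec:3}

Until the end of the proof of Theorem \ref{thm:crit} we fix $p\ge6$, $A$, $\eta$ and $E$ as in part (a). We may assume $\eta<1$, and we write $q=p/2$. Implicit constants may depend on $p,A,\eta$. Any other dependence is indicated, and no constant depends on $R$.

\subsection{Clusters and solutions}
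Fix a collection of pairwise disjoint $R^{-1/2}$-intervals centered in $E$, and dilate it by $R^{1/2}$. This does not affect $\Lambda_p$. We get unit intervals, and we call $X$ the closure of their union.

For an integer $j\ge0$, cut $X$ at each gap longer than $2^j$. The pieces are the \emph{clusters of level $j$}. A cluster $\tau$ remembers its level $\lev\tau$. Its \emph{descendants} are the clusters $\sigma\subset\tau$ with $\lev\sigma\le\lev\tau$, and $\cD_m(\tau)$ consists of those that are $m$ levels lower. The clusters of level $0$ are the \emph{leaves}, denoted by $\gamma$.

Taking $a_\zeta=1$ in the definition of $\Lambda_p$ and integrating near $0$ gives $(\#Z)^{p/2}\lesssim L^{3-\eta}$. As $p\ge6$, we get $\#Z\lesssim L^{1-\eta/3}$. A cluster of level $j$ and diameter $L2^j$ contains $\gtrsim L$ centers that are $2^j$-separated. Hence $L\le C_1$, for some $1\le C_1\lesssim1$. So each cluster $\tau$ of level $j$ satisfies
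\begin{equation}\label{eq:cluster}
\operatorname{diam}\tau\le|\tau|:=C_12^j,\qquad\dist(\tau,X\setminus\tau)>2^j,\qquad\#\cD_m(\tau)\lesssim2^m.
\end{equation}

A \emph{solution} is a function of the form
$$F(x,t)=\int_Xf(\xi)e(\xi x+\xi^2t)\,d\xi,\qquad f\in L^2(X).$$
We get $F_\tau$ by restricting $f$ to $\tau$. The function
$$\phi_0(x)=\frac{\cosh1-\cos x}{1+x^2}\sim\frac1{1+x^2}$$
has spectrum in $[-\frac1{2\pi},\frac1{2\pi}]$. Put $\psi(t)=\phi_0(t/2)^2$ and
$$\|F\|=\|\psi(t)F(x,t)\|_{L^p(\R^2)},\qquad w(\tau)=\sum_{\gamma\subset\tau}\|F_\gamma\|^2.$$
Theorem \ref{thm:crit}(a) will follow from the next result.

\begin{theorem}\label{thm:sol}
Each solution satisfies $\|F\|\lesssim(\sum_\gamma\|F_\gamma\|^2)^{1/2}$.
\end{theorem}

The letter $\J$ denotes a family of pairwise disjoint clusters. We write $F_\J=\sum_{\tau\in\J}F_\tau$, $w(\J)=\sum_{\tau\in\J}w(\tau)$ and
$$S_\J=\Big(\sum_{\tau\in\J}|F_\tau|^2\Big)^{1/2},\qquad\|F\|_{s,\J}=\Big(\sum_{\tau\in\J}\|F_\tau\|^s\Big)^{1/s}.$$
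We fix exponents $2<s<s_1<p$ by
$$s_1=\frac{2(p-2)}{p-3},\qquad\frac1s=\frac{1-\eta}2+\frac\eta{s_1}.$$
The following is a version of the high frequency lemma of Guth, Maldague and Wang \cite{GMW}. Off-diagonal terms are treated in a similar way in the diameter-free decoupling of Cushman, Demeter and Wu \cite{CDW}.

\begin{lemma}\label{lem:high}
For each $\J$ we have $\|S_\J\|\lesssim\|F\|_{s_1,\J}+w(\J)^{1/2}$.
\end{lemma}

\begin{proof}
Let $H_\tau=\psi^2(|F_\tau|^2-\sum_{\gamma\subset\tau}|F_\gamma|^2)$. Its spectrum consists of points $(\xi-\xi',\xi^2-\xi'^2+v)$ with $\xi,\xi'\in\tau$, $|\xi-\xi'|>1$ and $|v|\le\frac12$. So it lies in the double cone with slopes in $2\operatorname{conv}(\tau)+[-\frac12,\frac12]$. These cones are pairwise disjoint away from the origin. The Fourier projections $\Pi_\tau$ onto them are uniformly bounded on $L^p$, being built from half-plane projections.

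The map $(h_\tau)\mapsto\sum\Pi_\tau h_\tau$ is therefore bounded from $\ell^2L^2$ to $L^2$ and from $\ell^1L^p$ to $L^p$. By interpolation, it is bounded from $\ell^{s_1/2}L^q$ to $L^q$. It remains to note that $\|H_\tau\|_q\le\|F_\tau\|^2+w(\tau)$ and $\|S_\J\|^2\le\|\sum H_\tau\|_q+w(\J)$.
\end{proof}

\subsection{Harmonic majorants}
Let $P_y$ be the Poisson kernel, and let
$$V_F(x+iy,t)=P_y*|F(\cdot,t)|^2(x),\qquad V_\tau=V_{F_\tau}.$$
Gradients are taken in $(x,y)$. We often use Harnack's inequality $|\nabla\log U|\le1/y$ for positive harmonic functions on the upper half-plane.

Let $\rho=|\tau|$, $\xi\in\tau$ and $D=\frac1{2\pi i}\partial_x-\xi$. A smooth reproducing kernel and Cauchy--Schwarz give
\begin{equation}\label{eq:bern}
|F_\tau|^2+\rho^{-2}|DF_\tau|^2\lesssim P_{1/\rho}*|F_\tau|^2.
\end{equation}
Since $P_1\sim\phi_0$, we also have local orthogonality. If all members of $\J$ have level at least $j$, then
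\begin{equation}\label{eq:orth}
V_{F_\J}(x+iy,t)\sim\sum_{\tau\in\J}V_\tau(x+iy,t),\qquad y\ge2^{-j}.
\end{equation}
Apart from \eqref{eq:cluster}, the hypothesis on $E$ is only used in the next lemma.

\begin{lemma}\label{lem:row}
Let $y\le y'\le1$ be powers of $2$, let $I$ be an interval of length $y'$, and let $x_0\in I$. Then
$$\frac1{|I|}\int_IV_F(x+iy,t)^qdx\lesssim(y'/y)^{2-\eta}\,V_F(x_0+iy',t)^q.$$
\end{lemma}

\begin{proof}
Fix $t$. By \eqref{eq:orth} at both heights and Minkowski's inequality, we may assume $F=F_\sigma$ with $2^{\lev\sigma}=1/y$. The part of $|F|^2$ outside $3I$ contributes $O(V_F(x_0+iy'))$ to $V_F(x+iy)$ for $x\in I$. So it suffices to bound the mean of $|F|^p$ over $3I$.

Let $\phi$ be a Schwartz function adapted to $I$, with $|\phi|\ge1$ on $3I$ and spectrum in $[-1/y',1/y']$. Let $Z$ be a maximal $1/y'$-separated set of centers in $\sigma$. Splitting the spectrum of $\phi F$ according to the nearest point of $Z$, we write
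$$\phi F(x)=\int_{|h|\le3/y'}e(hx)\sum_{\zeta\in Z}a_\zeta(h)e(\zeta x)\,dh,\qquad\int\|a(h)\|_2^2\,dh=\|\phi F\|_2^2.$$
By Minkowski and Cauchy--Schwarz, the $L^p$ mean of $F$ over $3I$ is
$$\lesssim\Lambda_p(E,C_1y'/y)\,(y')^{-1/2}\|\phi F\|_2\lesssim(y'/y)^{\frac{2-\eta}p}V_F(x_0+iy')^{1/2}.\qedhere$$
\end{proof}

From now on $K\ge64$ is a power of $4$, $y_0$ is a power of $2$, and $y_k=K^ky_0$. A dyadic interval of length $y_k$ is said to have \emph{generation} $k$. Sums over $k$ start at $k=1$. We use the windows $W_m=[-m,m]\times[1/K,1]\subset\C$.

\begin{lemma}\label{lem:osc}
Let $F_\tau\ne0$, $\rho=|\tau|$, $\xi\in\tau$, $\lambda\ge0$, and
$$u(z,t)=\lambda+V_\tau(z+i/\rho,t).$$

(a) We have $|(\partial_t-2\xi\partial_x)\log u(x+iy,t)|\lesssim\rho/y$.

(b) There are continuous functions $0\le g_k(x,t)\lesssim_K1$ such that, for each $(x,t)$, all derivatives of orders $1$ to $4$ of
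$$(z,\vartheta)\mapsto\log u\Big(x+y_kz-2\xi\frac{\vartheta y_k}\rho,\;t+\frac{\vartheta y_k}\rho\Big)$$
are $O_K(g_k(x,t))$ on $W_5\times[-c_K,c_K]$.

(c) For each $t$, each interval $I_0$ of generation $k_0$ and each $x_0\in I_0$,
$$\frac1{|I_0|}\int_{I_0}u(x,t)^{1/2}\exp\Big(c_K\sum_{k\le k_0}g_k(x,t)^2\Big)dx\lesssim u(x_0+iy_{k_0},t)^{1/2}.$$
\end{lemma}

\begin{proof}
Computing on the Fourier side, we find
$$(\partial_t-2\xi\partial_x)^j|F_\tau|^2=\partial_x^jm_j,\qquad m_j=\sum_{l=0}^j\binom jlD^lF_\tau\,\overline{D^{j-l}F_\tau}.$$
The $m_j$ are real. By \eqref{eq:bern} and Harnack, $V_{DF_\tau}\lesssim\rho^2V_\tau$ at heights at least $1/\rho$, and this can be iterated. So if $C$ is large, the harmonic functions $v_j=(C\rho)^{-j}P_{y+1/\rho}*m_j$, $j\ge1$, satisfy
$$|v_j|\le u/2,\qquad(\partial_t-2\xi\partial_x)^ju=(C\rho)^j\partial_x^jv_j.$$
Put $U_0=u$ and $U_j=u+v_j$. These are positive, harmonic and comparable to $u$, and
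\begin{equation}\label{eq:vj}
|\nabla v_j|\lesssim u\,(|\nabla\log U_j|+|\nabla\log U_0|).
\end{equation}
The case $j=1$ and Harnack give (a).

Let $W^*=[-6,6]\times[\frac1{2K},2]$ and define
$$g_k(x,t)^2=\sum_{j\ge0}2^{-j-1}\iint_{x+y_kW^*}|\nabla\log U_j(\cdot,t)|^2.$$
By Harnack, $g_k\lesssim_K1$. Write $v_0=u$. By \eqref{eq:vj} and the Cauchy estimates for harmonic functions, on $x+y_kW_5$ we have
$$y_k^m|\nabla^mv_j(\cdot,t)|\le C_K^m\,m!\,2^{j/2}g_k(x,t)\,u(x+iy_k,t),\qquad m\ge1,\;j\ge0.$$
As the spectrum is compact, we have the everywhere convergent expansion
$$u\Big(z-2\xi\frac{\vartheta y_k}\rho,\;t+\frac{\vartheta y_k}\rho\Big)=\sum_{j\ge0}\frac{(C\vartheta)^j}{j!}y_k^j\partial_x^jv_j(z,t).$$
For $|\vartheta|\le c_K$ we differentiate term by term. In the variables of (b), the derivatives of $u$ of orders $1$ to $4$ are $O_K(g_k(x,t)u(x+iy_k,t))$. Also, $u\sim_Ku(x+iy_k,t)$ in this region, by (a) and Harnack. This proves (b).

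By Jensen's inequality in $j$, it suffices to prove (c) with $u$ replaced by $U=U_j$, and with $g_k^2$ replaced by $\iint_{x+y_kW^*}|\nabla\log U|^2$. We use the standard conditioning argument, see \cite{BM}. Run Brownian motion $B$ from $z_0=x_0+10iy_{k_0}$ until the time $T$ when it hits $\R$. Let $Q=\int_0^T|\nabla\log U|^2(B_r)\,dr$. By It\^o's formula, $(U(B_T)/U(z_0))^{1/2}e^{Q/8}$ is the final value of a positive local martingale starting at $1$. So its mean is at most $1$. If $\mathcal G$ is the Green function and $P(z,x)$ is the density of harmonic measure, then for $x\in I_0$
\begin{align*}
\mathbb E(Q\,|\,B_T=x)&=\iint\mathcal G(z_0,z)\frac{P(z,x)}{P(z_0,x)}|\nabla\log U(z)|^2\\
&\gtrsim_K\sum_{k\le k_0}\iint_{x+y_kW^*}|\nabla\log U|^2.
\end{align*}
Indeed, the windows have bounded overlap, and on them $\mathcal G(z_0,z)\gtrsim\operatorname{Im}z/y_{k_0}$ and $P(z,x)\gtrsim_K1/\operatorname{Im}z$. Also $P(z_0,x)\sim1/|I_0|$. The conditional Jensen inequality finishes the proof.
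\end{proof}

\subsection{Trees and rigidity}
A \emph{tree of depth $n$} is a family of clusters $\tau_\nu$, indexed by the binary words of length $|\nu|\le n$, such that $\tau_{\nu0}$ and $\tau_{\nu1}$ are disjoint descendants of $\tau_\nu$. Words of length $n$ are denoted by $\omega$, and the $\tau_\omega$ are the \emph{ends}. We write $F_\omega=F_{\tau_\omega}$, and $\omega\succeq\nu$ if $\omega$ begins with $\nu$. The tree is \emph{$\e_0$-separated} if
$$|\tau_{\nu0}|,\;|\tau_{\nu1}|\le\e_0\dist(\tau_{\nu0},\tau_{\nu1}),\qquad|\nu|<n.$$
If $l=l(\e_0)$ is large, each tree of depth $nl$ contains an $\e_0$-separated tree of depth $n$ whose ends are among the original ends. To see this, insert $l-1$ zeros after each letter, and use \eqref{eq:cluster} and the fact that the level drops with each letter.

Fix an $\e_0$-separated tree with all $F_\omega\ne0$, where $\e_0$ is small depending on $K$. Fix $\lambda\ge0$ and points $\xi_\nu\in\tau_\nu$. Let $u_\omega$ and $g_{\omega,k}$ be given by Lemma \ref{lem:osc} for $\tau_\omega$ and $\xi_\omega$. Define the averages
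$$\ell_\nu=2^{|\nu|-n}\sum_{\omega\succeq\nu}\log u_\omega,\qquad g_{\nu,k}^2=2^{|\nu|-n}\sum_{\omega\succeq\nu}g_{\omega,k}^2.$$
Given $(x,t)$ and $k\ge1$, put $L_\nu(z)=\ell_\nu(x+y_kz,t)$, and let $\partial_1$ be the derivative in $\operatorname{Re}z$. For $|\nu|<n$ we set
\begin{align*}
b_{\nu,k}(x,t)&=8\sup_{W_3}\big(|\nabla\partial_1L_\nu|+|\nabla^2\partial_1L_\nu|\big),\\
d_{\nu,k}(x,t)&=\sup_{W_4}\big(|\nabla(L_{\nu0}-L_{\nu1})|+|\nabla^2(L_{\nu0}-L_{\nu1})|\big).
\end{align*}

The quantity $d_{\nu,k}$ measures the disagreement between the two children. It is controlled by the Hilbert seminorm $\|\nabla(L_{\nu0}-L_{\nu1})\|_{H^3(W_4)}$. Since $L_\nu=\frac12(L_{\nu0}+L_{\nu1})$, the parallelogram law and Lemma \ref{lem:osc}(b) give the first of the relations
\begin{equation}\label{eq:mart}
\sum_{|\nu|<n}\frac{2^{-|\nu|}}nd_{\nu,k}^2\lesssim_K\frac{g_{\emptyset,k}^2}n,\qquad\sum_{|\nu|<n}\frac{2^{-|\nu|}}ng_{\nu,k}^2=g_{\emptyset,k}^2.
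\end{equation}
The second holds by definition. Note that the weights $2^{-|\nu|}/n$ add up to $1$.

The quantity $b_{\nu,k}$ controls the growth of $\ell_\nu$ towards the boundary. For fixed $t$ and $\nu$ let
$$G_k(x)=\int_{y_{k-1}}^{y_k}y\,\partial_y^2\ell_\nu(x+iy)\,dy,\qquad\Psi_k(x)=\int_{y_{k-1}}^{y_k}y\,\partial_x\ell_\nu(x+iy)\,dy.$$
Integration by parts and Harnack give
\begin{equation}\label{eq:gain}
\Big|\ell_\nu(x+iy_{k_1})-\ell_\nu(x+iy_{k_2})-\sum_{k_1<k\le k_2}G_k(x)\Big|\le2.
\end{equation}
Also $|\Psi_k|\le y_k$. Since $\ell_\nu$ is superharmonic, on $[x-3y_k,x+3y_k]$ we have
\begin{equation}\label{eq:Psi}
G_k\le-\Psi_k',\qquad|\Psi_k'|+y_k|\Psi_k''|\le b_{\nu,k}(x,t).
\end{equation}

For $|\nu|<n$ let $\delta_\nu=\xi_{\nu0}-\xi_{\nu1}$ and $c_\nu=\frac12(\xi_{\nu0}+\xi_{\nu1})$. A \emph{$\nu$-line} is a line $x(t)=x_0-2c_\nu t$. Let $h_\nu$ be the largest power of $2$ not exceeding $\e_0/|\delta_\nu|$. A \emph{time interval of generation $k$} is a dyadic interval of length $h_\nu y_k$. It has $K$ children of generation $k-1$. Lemma \ref{lem:osc}(a) and Harnack give the following local constancy.
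\begin{itemize}
\item[(LC)] Let $\omega\succeq\nu$ and $k'\ge k$. Then $u_\omega(x+iy_{k'},t)$ changes by a factor of at most $C_0\lesssim1$ as $(x,t)$ moves along a horizontal interval of generation $k$, or along a $\nu$-line during a time interval of generation $k$. The same holds for $u_\omega-\lambda$.
\end{itemize}

\begin{lemma}[Rigidity]\label{lem:rigid}
Fix a $\nu$-line $x(t)$ and a time interval $T$ of generation $k\ge1$. Let
$$b_T=\sup_{t\in T}b_{\nu,k}(x(t),t),\qquad g_T=\inf_{t\in T}g_{\nu,k}(x(t),t).$$
Either $b_T\le C_K\e_0g_T$, or $T$ has three \emph{exceptional} children such that
$$d_{\nu,k}(x,t)\gtrsim_K\e_0b_T$$
whenever $t\in T$ lies outside them and $|x-x(t)|\le y_k$.
\end{lemma}

\begin{proof}
For each word $\mu$ let $L_\mu(z,t)=\ell_\mu(x(t)+y_kz,t)$. Fix any $t_1\in T$. For $\omega\succeq\nu$, let $\mathcal L_\omega$ be the function in Lemma \ref{lem:osc}(b) at the point $(x(t_1),t_1)$. Then
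$$L_\omega(z,t)=\mathcal L_\omega\Big(z+2(\xi_\omega-c_\nu)\frac{t-t_1}{y_k},\;|\tau_\omega|\frac{t-t_1}{y_k}\Big).$$
For $t\in T$, both displacements are $O(\e_0)$. We have $|\tau_\omega|\le\e_0|\delta_\nu|$ and $2(\xi_\omega-c_\nu)=(\pm1+O(\e_0))\delta_\nu$, with the plus sign for $\omega\succeq\nu0$ and the minus sign for $\omega\succeq\nu1$. We differentiate, average over $\omega$, and take the infimum over $t_1$. For $t,t'\in T$ we get, with errors measured in $C^2(W_3)$,
\begin{align*}
\frac{y_k}{\delta_\nu}\partial_t(L_{\nu0}-L_{\nu1})(\cdot,t)&=2\partial_1L_\nu(\cdot,t)+O_K(\e_0g_T),\\
\partial_1L_\nu(\cdot,t)&=\partial_1L_\nu(\cdot,t')+O_K(\e_0g_T).
\end{align*}
Assume $b_T>C_K\e_0g_T$ with $C_K$ large. There are $z\in W_3$, $t'\in T$ and a derivative $\partial^\beta$ in $z$, of order $1$ or $2$, such that $|\partial^\beta\partial_1L_\nu(z,t')|\gtrsim b_T$. So the function $f(t)=\partial^\beta(L_{\nu0}-L_{\nu1})(z,t)$ satisfies $|f'|\gtrsim\e_0b_T/|T|$ on all of $T$. Let $t_*$ minimize $|f|$ on the closure of $T$. Outside the three children nearest to $t_*$ we have $|f|\gtrsim\e_0b_T/K$. Finally, $x(t)+y_kW_3\subset x+y_kW_4$.
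\end{proof}

\section{Decoupling into clusters, the sparse case}\label{sec:4}

Put $\kappa=\frac1{12p}$. The strict ancestors of the members of $\J$ are called \emph{inner}. We say that $\J$ is \emph{$B$-sparse} if each inner cluster has at most $B2^{\kappa m}$ inner descendants $m$ levels below it, for all $m$. Nothing is assumed about $X$ inside the members of $\J$.

\begin{proposition}\label{prop:sparse}
If $\J$ is $B$-sparse, then $\|F_\J\|\lesssim_B\|F\|_{s,\J}+w(\J)^{1/2}$.
\end{proposition}

In this section we assume $F=F_\J$, and all clusters are either inner or in $\J$. We need a form of the Chang--Wilson--Wolff inequality \cite{CWW}, whose short proof we include.

\begin{lemma}\label{lem:CWW}
Consider finitely many intervals $I$ of generation at most $k_0$. Let $A_I\in C^1(\R)$ be supported in $3I$, with mean zero and $|A_I'|\le\beta_I/|I|$. Then for each $I_0$ of generation $k_0$, with an absolute constant $C$,
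$$\frac1{|I_0|}\int_{I_0}\exp\Big(\sum_IA_I-C\sum_I\beta_I^21_{3I}\Big)\le C.$$
\end{lemma}

\begin{proof}
Fix $r\in\{0,1,2\}$. The partitions of $\R$ with endpoints $4^ly_0(3\Z+r)$, $l\in\Z$, are nested, since $4\equiv1\pmod3$. Each $3I$ is an atom of one of these three filtrations. By H\"older's inequality we may assume it is always the same one. On an atom $J$, the martingale difference of $\sum A_I$ is bounded by $d_J=C\sum_{3I\supset J}\beta_I|J|/|I|$. By Young's inequality, $\sum_Jd_J^21_J\lesssim\sum_I\beta_I^21_{3I}$. Cover $I_0$ by two atoms of length $3|I_0|$, and iterate Hoeffding's inequality on each of them.
\end{proof}

\begin{lemma}[Broad estimate]\label{lem:broad}
Let $\J$ be $B$-sparse. There are $\e_0$ and $n$, depending on $B$, such that each $\e_0$-separated tree of depth $n$ satisfies, for each $\e>0$,
$$\|\min_\omega|F_\omega|\,\|\le\e\max_\omega\|F_\omega\|+C_{B,\e}\|S_\J\|.$$
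\end{lemma}

\begin{proof}
We will choose $K$, then $\e_0$, then $n$. We may assume all $F_\omega\ne0$. Take $y_0\le1/|\tau_\emptyset|$ such that $y_{\bar k}=1$ for some $\bar k$. Only generations $0\le k\le\bar k$ are used. Let $\cM$ be the Hardy--Littlewood maximal operator in $x$. Fix $\lambda>0$, and call $(x,t)$ \emph{good} if $\cM(S_\J^2)(x,t)\le\lambda$. Let $N\ge1$.
\medskip

\noindent Step 0. Slow growth at good points. We claim that at a good point, for all $\omega$, $\nu$ and $k$,
\begin{equation}\label{eq:slow}
u_\omega(x+i,t)\lesssim\lambda,\qquad G_k(x)\le\kappa\log K+O_B(1).
\end{equation}
For $0\le j\le\lev\tau_\omega$, let $\J_j$ consist of those descendants of $\tau_\omega$ which are either members of $\J$ of level at least $j$, or inner of level $j$. If $j'\le j$, each element of $\J_j$ contains $\lesssim B2^{\kappa(j-j')}$ elements of $\J_{j'}$, by sparseness. Thus \eqref{eq:orth} and Cauchy--Schwarz give
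\begin{align*}
V_{\tau_\omega}(x+i2^{-j})&\lesssim B2^{\kappa(j-j')}\sum_{\sigma\in\J_{j'}}V_\sigma(x+i2^{-j})\\
&\lesssim B2^{\kappa(j-j')}\big(\lambda+V_{\tau_\omega}(x+i2^{-j'})\big).
\end{align*}
In the last step, the members of $\J$ contribute at most $\lambda$. For inner $\sigma$ we used $V_\sigma(x+i2^{-j})\lesssim V_\sigma(x+i2^{-j'})$, a consequence of \eqref{eq:bern}, and then \eqref{eq:orth}. Since $y_k+1/|\tau_\omega|\sim2^{-j}$ for $j=\min(\lev\tau_\omega,\log_2\frac1{y_k})$, we get $u_\omega(x+iy_{k-1})\lesssim BK^\kappa u_\omega(x+iy_k)$. With \eqref{eq:gain}, this proves the second claim. The first follows from \eqref{eq:orth} and $\J_0\subset\J$.
\medskip

\noindent Step 1. Horizontal lines. Put $a_{\nu,k}=\min(b_{\nu,k}^2,1)$. Fix $t$, $\nu$ and an interval $I_0$ of generation $k_0$. We show that, outside a set of measure $O(e^{-N}|I_0|)$, each good point of $I_0$ satisfies
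\begin{equation}\label{eq:step1}
3p\big(\ell_\nu(x+iy_0)-\ell_\nu(x+iy_{k_0})\big)\le N+O(1)+\frac{\log K}2\sum_{k\le k_0}a_{\nu,k}.
\end{equation}
Call an interval $I$ of generation $k$ \emph{quiet} if $b_I:=\inf_{3I}b_{\nu,k}\le1$. Take a smooth partition of unity $\chi_I$ adapted to the intervals $3I$ with $I$ of generation $k$. Let $\chi$ be the sum of the $\chi_I$ over quiet $I$, and let $A_I=-(\chi_I\Psi_k)'$. By \eqref{eq:Psi},
$$G_k\le\sum_{I\text{ quiet}}A_I+\chi'\Psi_k+(1-\chi)G_k.$$
The last two terms vanish at $x$ unless $a_{\nu,k}(x)=1$, and $|\chi'\Psi_k|\lesssim1$. So at good points, by \eqref{eq:slow},
\begin{equation}\label{eq:Gk}
G_k\le\sum_{I\text{ quiet}}A_I+(\kappa\log K+O_B(1))\,a_{\nu,k}.
\end{equation}

Let $e_k(x)=y_k|\partial_x\ell_\nu(x+iy_k)|\le1$. The oscillation of $y_k\partial_x\ell_\nu$ on $x+y_kW_3$ is at most $b_{\nu,k}(x)$. This has two consequences. First, $e_{k-1}\le e_k/K+a_{\nu,k}^{1/2}$, so
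$$\sum_{k\le k_0}e_k^2\lesssim1+\sum_{k\le k_0}a_{\nu,k}.$$
Second, $\sup_{3I}|\Psi_k|\le y_k(b_I+e_k(x))$ for each $x\in3I$. Together with \eqref{eq:Psi}, this shows that for quiet $I$ the number $\beta_I=y_k\|A_I'\|_\infty$ satisfies $\beta_I^2\lesssim a_{\nu,k}+e_k^2$ on $3I$.

Apply Lemma \ref{lem:CWW} to the functions $3pA_I$, where $I$ is quiet, of generation at most $k_0$, and $3I$ meets $I_0$. Outside a set of measure $O(e^{-N}|I_0|)$ we get
$$3p\sum_IA_I\le N+O\Big(1+\sum_{k\le k_0}a_{\nu,k}\Big).$$
Since $3p\kappa=\frac14$, \eqref{eq:step1} follows from \eqref{eq:gain} and \eqref{eq:Gk} if $K$ is large depending on $B$. This fixes $K$.
\medskip

\noindent Step 2. The $\nu$-lines. Fix a $\nu$-line and a time interval $T_0$ of generation $k_0$. We show that, outside a set of times of measure $e^{-N}|T_0|$, on this segment
\begin{equation}\label{eq:step2}
\frac{\log K}2\sum_{k\le k_0}a_{\nu,k}\le N+C_K\sum_{k\le k_0}\big(\e_0^{-2}d_{\nu,k}^2+\e_0^2g_{\nu,k}^2\big).
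\end{equation}
For $T\subset T_0$ of generation $k\ge1$, let $a_T=\min(b_T^2,1)$. If the first alternative of Lemma \ref{lem:rigid} holds, put $Y_T=0$. Otherwise put $Y_T=\frac12a_T\log K$ on the exceptional children of $T$, and $Y_T=-a_T$ on the other children. In both cases
$$\frac{\log K}2a_{\nu,k}\le Y_T+C_K\big(\e_0^{-2}d_{\nu,k}^2+\e_0^2g_{\nu,k}^2\big)\quad\text{on }T.$$
The mean of $e^{Y_T}$ over $T$ is at most $1$, because the function $\frac3KK^{a/2}+(1-\frac3K)e^{-a}$ is convex, and is at most $1$ at $a=0$ and at $a=1$. As $Y_T$ is constant on each child, the mean of $\exp(\sum_TY_T1_T)$ over $T_0$ is at most $1$. Chebyshev's inequality gives \eqref{eq:step2}.
\medskip

\noindent Step 3. Stopping times. We work in a strip $\R\times[m,m+1)$, $m\in\Z$. Let $\Gamma$ be large, and define two subsets of the strip by
$$U=\{(x,t)\text{ good}:\;\min_\omega|F_\omega|^2>\Gamma\lambda\},\qquad O=\{\max_\omega\cM(|F_\omega|^2)>C_0^{-3}\lambda\}.$$
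For $l\in\{0,1,2,3\}$, let $k_\nu^l(x,t)$ be the largest $k\in[0,\bar k]$ such that
$$\max_{\omega\succeq\nu}\,(u_\omega(x+iy_k,t)-\lambda)>C_0^{-l}\lambda,$$
and let it be $-\infty$ if there is none. We have $k_\nu^l\le k_\emptyset^l$. These numbers are nonnegative on $U$, by \eqref{eq:bern}, and they equal $-\infty$ outside $O$.

Fix $l\le2$, and a horizontal line or a $\nu$-line. Mark an interval of generation $k$ on it if the interval contains a point where $k_\nu^l\ge k$. On a maximal marked interval, of generation $k_0$, maximality and (LC) give
$$k_\nu^l\le k_0\le k_\nu^{l+1}.$$
So the maximal marked intervals are disjoint, lie in $O$, and cover the part of $U$ on the line. At each point of $U$ in such an interval,
\begin{equation}\label{eq:top}
u_\omega(x+iy_{k_0},t)\lesssim_K\lambda,\qquad\omega\succeq\nu.
\end{equation}
This follows from $k_\nu^l\le k_0$ and Harnack if $k_0<\bar k$, and from \eqref{eq:slow} if $k_0=\bar k$.

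On the maximal marked intervals we apply Step 1 with $l=0$, Step 2 with $l=1$, and Lemma \ref{lem:osc}(c) with $l=2$, $\nu=\emptyset$. In the last case we use $u_\omega\ge\lambda$, \eqref{eq:top} and H\"older's inequality in $\omega$. By Fubini, outside a set of measure $O_{K,n}(e^{-N}|O|)$, each point of $U$ satisfies, for all $|\nu|<n$,
\begin{align*}
3p\log\Gamma&\le N+O_K(1)+\frac{\log K}2\sum_{k\le k_\nu^1}a_{\nu,k},\\
\frac{\log K}2\sum_{k\le k_\nu^1}a_{\nu,k}&\le N+C_K\sum_{k\le k_\emptyset^2}\big(\e_0^{-2}d_{\nu,k}^2+\e_0^2g_{\nu,k}^2\big),\\
\sum_{k\le k_\emptyset^2}g_{\emptyset,k}^2&\le C_KN.
\end{align*}
Averaging over $\nu$ and using \eqref{eq:mart}, we get
$$3p\log\Gamma\le2N+O_K(1)+C_K\Big(\frac1{\e_0^2n}+\e_0^2\Big)N\le3N+O_K(1),$$
if we choose $\e_0$ small and then $n$ large. This inequality is false when $N=p\log\Gamma-C_K'$ with $C_K'$ large. For this $N$, all of $U$ lies in the exceptional set. Thus
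$$|U|\lesssim_B\Gamma^{-p}|O|.$$
We integrate this against $\lambda^{q-1}d\lambda$ and use the maximal theorem. On each strip,
$$\int\min_\omega|F_\omega|^p\lesssim_B\Gamma^q\int S_\J^p+\Gamma^{q-p}\sum_\omega\int|F_\omega|^p.$$
Finally, we sum over the strips with weights $\psi(m)^p$ and take $\Gamma$ large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sparse}]
Normalize so that $\|F\|_{s,\J}+w(\J)^{1/2}=1$, and put
$$\mu(\tau)=w(\tau)+\sum_{\sigma\in\J,\;\sigma\subset\tau}\|F_\sigma\|^s\le2.$$
This is additive, and $w(\tau)^{1/2}\le\mu(\tau)^{1/s}$. We ignore clusters with $\mu(\tau)=0$. Let $D_0$ be the maximum of $\|F_\tau\|/\mu(\tau)^{1/s}$, attained at $\tau_0$. We need to prove $D_0\lesssim_B1$.

We claim that for each $\tau$, $d\ge1$ and $\e>0$ there is a set of $O_{d,\e}(1)$ trees of depth $d$ rooted at $\tau$ such that
\begin{equation}\label{eq:BN}
|F_\tau|\le C_{d,\e}\max_{\text{trees}}\min_\omega|F_\omega|+H,\qquad\|H\|\le(\e D_0+C_{d,\e})\mu(\tau)^{1/s}.
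\end{equation}
An empty maximum is $0$. If $\tau\in\J$ we take $H=|F_\tau|$.

Let $d=1$, let $\tau$ be inner, and let $1\gg\e_1\gg\e_2>0$. Let $\mathcal L$ consist of the maximal descendants $\sigma$ of $\tau$ such that $\sigma\in\J$ or $\mu(\sigma)\le\e_1\mu(\tau)$. Then $F_\tau=F_{\mathcal L}$. The parents of the members of $\mathcal L$ have mass larger than $\e_1\mu(\tau)$, so they lie on at most $1/\e_1$ chains. Consider the members whose parents lie on one chain, and let $\xi_0$ be a point common to these parents. There are $O(1)$ such members of each level $j$. Apart from at most one containing $\xi_0$, they are at distance $\sim2^j$ from $\xi_0$, and at distance larger than $2^j$ from the rest of $X$. So the Littlewood--Paley inequality in $x$, centered at $\xi_0$, applies to them.

Let $\mathcal L'=\{\sigma\in\mathcal L:\;\mu(\sigma)\le\e_2\mu(\tau)\}$. By the above and Lemma \ref{lem:high},
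$$\|F_{\mathcal L'}\|\lesssim\e_1^{-1}\|S_{\mathcal L'}\|\lesssim\e_1^{-1}\big(1+D_0\e_2^{\frac1s-\frac1{s_1}}\big)\mu(\tau)^{1/s}.$$
At most $1/\e_2$ members remain. Their sum is bounded pointwise by
$$\max_{\sigma\in\mathcal L}|F_\sigma|+\e_2^{-1}\max_{\sigma\ne\sigma'\in\mathcal L\setminus\mathcal L'}\min(|F_\sigma|,|F_{\sigma'}|).$$
The first term has norm at most $\|F\|_{p,\mathcal L}\le(1+D_0\e_1^{\frac1s-\frac1p})\mu(\tau)^{1/s}$. Choosing $\e_1$ and then $\e_2$ proves \eqref{eq:BN} for $d=1$.

For $d>1$, apply the case $d-1$, with a much smaller $\e$, to both members of each pair $\sigma,\sigma'$. Then use $\min(a+H,b+H')\le\min(a,b)+H+H'$ and $\min(\max_ia_i,\max_jb_j)=\max_{i,j}\min(a_i,b_j)$. This proves the claim.

Let $\e_0,n$ be as in Lemma \ref{lem:broad}. We use \eqref{eq:BN} with $\tau=\tau_0$, $d=nl(\e_0)$ and $\e=\frac14$, and pass to an $\e_0$-separated subtree of each tree. Let $\J'$ consist of the members of $\J$ inside $\tau_0$. It is $B$-sparse, and $\|S_{\J'}\|\lesssim\mu(\tau_0)^{1/s}$ by Lemma \ref{lem:high}. Also $\|F_\omega\|\le D_0\mu(\tau_0)^{1/s}$. Lemma \ref{lem:broad} for $\J'$, with a small enough $\e$, gives $D_0\le\frac12D_0+O_B(1)$.
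\end{proof}

\section{Decoupling into clusters, the general case}\label{sec:5}

Without sparseness, we lose a small power of the ratio of the two scales.

\begin{proposition}\label{prop:dense}
For each $\e>0$, each cluster $\tau$ and each $0\le m\le\lev\tau$,
$$\|F_\tau\|\lesssim_\e2^{\e m}\big(\|F\|_{s,\cD_m(\tau)}+w(\tau)^{1/2}\big).$$
\end{proposition}

\begin{proof}
We will find a finite set $\mathcal S$ of positive integers, depending on $\e$, such that
\begin{equation}\label{eq:onestep}
\|F_\tau\|\le\max_{m\in\mathcal S}2^{\e m}\|F\|_{s,\cD_m(\tau)}+C_\e w(\tau)^{1/2}\qquad\text{if }\lev\tau\ge\max\mathcal S.
\end{equation}
This suffices. Indeed, let $\Delta(m)\lesssim2^m$ be the best constant in the proposition, without the factor $2^{\e m}$. Since $s>2$, \eqref{eq:onestep} gives
$$\Delta(m)\le\max_{m'\in\mathcal S}2^{\e m'}\Delta(m-m')+C_\e,\qquad m\ge\max\mathcal S.$$
Hence $\Delta(m)\lesssim_\e2^{2\e m}$.

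Fix an integer $J\ge2/\e$. We choose $K$, $1/\e_0$, $n$, $m_0$, $M$ in this order, each large depending on $\e$, $J$ and the previous ones. Put $M_i=2^iM$ and
$$\mathcal S=\{m_0\}\cup\{m_0+M_i\log_2K:\;0\le i\le J\}.$$

\noindent Step 0. Reduction to a tree. A subset of $\cD_{m_0}(\tau)$ that does not contain the ends of a tree of depth $d$ has at most $(Cm_0)^d$ elements. This follows by induction on $d$. Indeed, at most one child of each cluster can contain the ends of a tree of depth $d-1$ from the subset. Descending from $\tau$ through such children splits the subset into $O(m_0)$ parts, each of which is a singleton or contains no tree of depth $d-1$.

At a given point, apply this with $d=nl(\e_0)$ to the set of those $\sigma$ with $|F_\sigma|\ge|F_\tau|/(2\#\cD_{m_0}(\tau))$. We get
$$|F_\tau|\le2(Cm_0)^d\max_{\sigma\in\cD_{m_0}(\tau)}|F_\sigma|+C_{m_0}\max_{\text{trees}}\min_\omega|F_\omega|.$$
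The last maximum is over $O_{m_0}(1)$ trees that are $\e_0$-separated, have depth $n$, and have ends in $\cD_{m_0}(\tau)$. If $m_0$ is large, the first term has norm at most $\frac122^{\e m_0}\|F\|_{s,\cD_{m_0}(\tau)}$.

Fix one of the trees, with all $F_\omega\ne0$. Take $\lambda=0$ and $y_0=2^{m_0-\lev\tau}$. For $0\le k\le M_J$ we have $y_k\le1$ and $u_\omega(x+iy_k,t)\sim V_{\tau_\omega}(x+iy_k,t)$. Also $h_\nu\le y_0$, by \eqref{eq:cluster}, and $\min_\omega|F_\omega|^2\lesssim\exp\ell_\nu(x+iy_0,t)$ for each $\nu$, by \eqref{eq:bern}.
\medskip

\noindent Step 1. Patterns. Fix $|\nu|<n$. A \emph{cell} of generation $k$ is a set $\{(x,t):\;x+2c_\nu t\in I,\;t\in T\}$, with $I$ and $T$ of generation $k$. The children of $T$ divide it into $K$ \emph{rows}. Let $b_T$ refer to the $\nu$-line through the center of the cell. Since $g_T\lesssim_K1$ and $\e_0$ is small, the second alternative of Lemma \ref{lem:rigid} holds whenever $b_T>1$. At a point of the cell, we call the generation $k$
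\begin{itemize}
\item \emph{quiet}, if $b_T\le1$;
\item \emph{rigid}, if $b_T>1$ and the point lies in one of the three exceptional rows;
\item \emph{bad}, otherwise.
\end{itemize}
The list of types of the generations $1,\ldots,M_J$ is the \emph{$\nu$-pattern} of the point.

If $k$ is bad, then $d_{\nu,k}\gtrsim_K\e_0$ at the point. By \eqref{eq:mart}, each point has some $\nu$ for which the number of bad generations is at most $C_K\e_0^{-2}M_J/n$. This is at most $M/J$ if $n$ is large.

So fix $\nu$ and a pattern with at most $M/J$ bad generations. Let $r(k)$ be the number of rigid generations up to $k$. Let $U_k$ be the set of points that follow the pattern in all generations larger than $k$. It is a union of cells of generation $k$. Put
$$\cE_k=\int_{U_k}\psi(t)^p\exp\big(q\,\ell_\nu(x+iy_k,t)\big)\,dxdt.$$
We need to bound $\cE_0$. The numbers $r(M_i)/M_i$ lie in $[0,1]$, so there is $k=M_i$, $i<J$, with
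\begin{equation}\label{eq:double}
2r(k)-r(2k)\le2k/J.
\end{equation}
We fix this $k$, and put $m=m_0+k\log_2K$.
\medskip

\noindent Step 2. The generations up to $k$. We compare $\cE_{j-1}$ and $\cE_j$ on each cell of generation $j$. By (LC), the integrand of $\cE_j$ is constant on the cell, up to a factor $O(1)$. If $j$ is quiet, \eqref{eq:gain} and \eqref{eq:Psi} give $\cE_{j-1}\lesssim\cE_j$. In all cases, Lemma \ref{lem:row} and H\"older's inequality in $\omega$ show that the integral over each row grows by a factor $O(K^{2-\eta})$. So $\cE_{j-1}\lesssim K^2\cE_j$ if $j$ is bad. If $j$ is rigid, only three of the $K$ rows count, and $\cE_{j-1}\lesssim K^{1-\eta}\cE_j$. Thus
\begin{equation}\label{eq:E0}
\cE_0\le C^kK^{(1-\eta)r(k)+2M/J}\cE_k,
\end{equation}
with $C$ independent of $K$.
\medskip

\noindent Step 3. The generations between $k$ and $2k$. Let $\cD$ consist of those $\sigma\in\cD_m(\tau)$ that lie in some $\tau_\omega$ with $\omega\succeq\nu$. Note that $2^{\lev\sigma}=1/y_k$. By \eqref{eq:orth},
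$$\exp\ell_\nu(x+iy_k,t)\lesssim\sum_{\sigma\in\cD}V_\sigma(x+iy_k,t).$$
Fix $\sigma\in\cD$ and $\xi\in\sigma$. Consider a segment of a line $x+2\xi t=\text{const}$ over a time interval of generation $2k$. Its duration is $h_\nu y_{2k}\le y_k^2$. By Lemma \ref{lem:osc}(a), $V_\sigma(x+iy_k,t)$ is constant on it up to a factor $O(1)$, and so is $\psi$.

Since $|\xi-c_\nu|\le|\delta_\nu|$, during a time interval of generation $j$ the segment meets at most two cells of generation $j$. If $j\in(k,2k]$ is rigid, it therefore meets $U_k$ during at most six of the $K$ children of that interval. So the density of $U_k$ in the segment is at most
$$\varpi^p:=(6/K)^{r(2k)-r(k)}.$$
It follows that $\int_{U_k}\psi^pV_\sigma(x+iy_k,t)^q\lesssim\varpi^p\|F_\sigma\|^p$. For $\mathcal C\subset\cD$, Minkowski's inequality and Lemma \ref{lem:high} now give
$$\Big(\int_{U_k}\psi^p\Big(\sum_{\sigma\in\mathcal C}V_\sigma(x+iy_k,t)\Big)^q\Big)^{1/p}\lesssim\min\big(\varpi\|F\|_{2,\mathcal C},\|F\|_{s_1,\mathcal C}\big)+w(\tau)^{1/2}.$$
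The minimum is $\lesssim\varpi^{1-\eta}\|F\|_{s,\cD}$ if the norms $\|F_\sigma\|$, $\sigma\in\mathcal C$, are comparable. This is by the definition of $s$. The same bound holds if all these norms are at most $\|F\|_{s,\cD}/\#\cD$. We can split $\cD$ into $O(m)$ classes of these two kinds. Hence
$$\cE_k^{1/p}\lesssim m\big(\varpi^{1-\eta}\|F\|_{s,\cD_m(\tau)}+w(\tau)^{1/2}\big).$$
Combining this with \eqref{eq:E0} and \eqref{eq:double}, we find
$$\cE_0^{1/p}\lesssim m\big(C^kK^{4k/J}\big)^{1/p}\|F\|_{s,\cD_m(\tau)}+C_\e w(\tau)^{1/2}.$$

It remains to sum over the trees, the words $\nu$ and the at most $3^{M_J}$ patterns. We choose $K$ so that $C$ and $3^{2^J}$ are at most $K^{1/J}$. The sum is then at most $C_\e w(\tau)^{1/2}$ plus the maximum over $k=M_i$ of
$$C_{m_0}\,m\,K^{(1+\frac5p)k/J}\|F\|_{s,\cD_m(\tau)}.$$
If $M$ is large, the coefficient is at most $\frac12K^{2k/J}\le\frac122^{\e m}$. This proves \eqref{eq:onestep}.
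\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:crit}}\label{sec:6}

\begin{proof}[Proof of Theorem \ref{thm:sol}]
Let $D$ be the best constant for our fixed set $X$. It is finite, by Cauchy--Schwarz. Take a solution with $\sum_\gamma\|F_\gamma\|^2=1$. Put $\kappa'=\kappa/3$, and fix an integer $L$ such that
\begin{equation}\label{eq:L}
\frac4{L\kappa'}<\frac12-\frac1s.
\end{equation}
Fix large integers $m_0,\ldots,m_L$, each a sufficiently large multiple of the previous one. Finally, let $N$ be large. Call a cluster \emph{terminal} if it is a leaf or if $w(\tau)\le2^{-N}$. We will decouple $F$ into terminal clusters, losing only a small power of $2^N$.
\medskip

\noindent Step 1. Sorting the leaves. Let $H(\tau)=\min(N,\log_2\frac1{w(\tau)})$, and let $\gamma_j$ be the ancestor of level $j$ of the leaf $\gamma$. An \emph{$m$-block} is an interval of levels $[jm,(j+1)m]$. Its \emph{drop} along $\gamma$ is $H(\gamma_{jm})-H(\gamma_{(j+1)m})\ge0$. Put
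$$e_m(\gamma)=\sum_{m\text{-blocks}}(\text{drop}-\kappa'm)_+.$$
Then $N\ge e_{m_0}(\gamma)\ge\ldots\ge e_{m_L}(\gamma)\ge0$. So for each $\gamma$ we can choose $i<L$ with $e_{m_i}(\gamma)-e_{m_{i+1}}(\gamma)\le N/L$. Write $m=m_i$ and $m'=m_{i+1}$.

Call an $m'$-block \emph{dense} for $\gamma$ if its drop exceeds $\kappa'm'$. Call an $m$-block \emph{special} for $\gamma$ if its drop exceeds $2\kappa'm$ and the $m'$-block containing it is not dense. Each special block contributes at least $\kappa'm$ to $e_m-e_{m'}$. So $\gamma$ has at most $N/(L\kappa'm)$ special blocks.

Number the elements of each $\cD_m(\sigma)$. There are at most $4^m$ of them. For each special block $[jm,(j+1)m]$ of $\gamma$, from the top down, record the number of $\gamma_{jm}$ in $\cD_m(\gamma_{(j+1)m})$. This gives a word. We do not record the positions of the blocks. Sorting the leaves by $i$ and by this word produces at most
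\begin{equation}\label{eq:classes}
2L\cdot2^{\frac{2N}{L\kappa'}}
\end{equation}
classes. Fix a class $\mathcal A$, and let $G=\sum_{\gamma\in\mathcal A}F_\gamma$.
\medskip

\noindent Step 2. One round of decoupling. Let $\tau$ be a non-terminal cluster whose level is divisible by $m'$. A descendant $\sigma$ of $\tau$ is \emph{continuing} if it is not terminal, and it contains a leaf $\gamma\in\mathcal A$ for which no $m'$-block meeting the open interval $(\lev\sigma-1,\lev\tau)$ is dense. This property passes to ancestors, up to $\tau$. Let $\J$ consist of the maximal descendants of $\tau$ that are not continuing. The inner clusters of $\J$ are the continuing clusters and the strict ancestors of $\tau$.

We claim that $\J$ is $O_m(1)$-sparse. Let $\sigma$ be continuing, with level divisible by $m$. Let $\sigma'\in\cD_m(\sigma)$ be continuing, as witnessed by $\gamma$. At most $2^{2\kappa'm}$ clusters $\sigma'$ have $w(\sigma')\ge2^{-2\kappa'm}w(\sigma)$. For any other $\sigma'$, the block $[\lev\sigma',\lev\sigma]$ is special for $\gamma$. Since the $m'$-block containing it is known not to be dense, the number of higher special blocks of $\gamma$ is determined by $\sigma$. So the word of $\mathcal A$ determines $\sigma'$. Altogether there are at most $2^{2\kappa'm}+1\le2^{\kappa m}$ choices of $\sigma'$, and the claim follows by iteration. Proposition \ref{prop:sparse} gives
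$$\|G_\tau\|\lesssim_m\|G\|_{s,\J}+w(\tau)^{1/2}.$$

We keep the terminal members of $\J$. Let $\sigma\in\J$ be non-terminal, and let $j'$ be the largest multiple of $m'$ strictly below $\lev\sigma$. Each leaf of $\mathcal A$ in $\sigma$ has a dense block between the levels $j'$ and $\lev\tau$. So each descendant $\tau'$ of $\sigma$ of level $j'$ with $G_{\tau'}\ne0$ satisfies
\begin{equation}\label{eq:progress}
H(\tau')\ge H(\tau)+\kappa'm'.
\end{equation}
We decouple $G_\sigma$ into these descendants by Proposition \ref{prop:dense}, with $\e=1/L$. Since $m'$ is large depending on $m$ and $L$, we arrive at
\begin{equation}\label{eq:round}
\|G_\tau\|\le2^{2m'/L}\big(\|G\|_{s,\J'}+w(\tau)^{1/2}\big).
\end{equation}
Here $\J'$ consists of disjoint descendants of $\tau$. Each of them is terminal, or else has level divisible by $m'$ and satisfies \eqref{eq:progress}.
\medskip

\noindent Step 3. Iteration. Start from $X$, viewed as a cluster of high level divisible by $m'$, and apply \eqref{eq:round} repeatedly. In each round, the terms $w(\tau)^{1/2}$ have $\ell^s$ norm at most $1$. By \eqref{eq:progress}, after at most $\frac N{\kappa'm'}+1$ rounds we are left with a family $\J''$ of terminal clusters. Therefore
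$$\|G\|\lesssim2^{\frac{2N}{L\kappa'}}\big(\|G\|_{s,\J''}+N\big).$$
We have $\|G_\sigma\|\le Dw(\sigma)^{1/2}$ for each cluster, and $\|G_\gamma\|\le w(\gamma)^{1/2}$ for leaves. So $\|G\|_{s,\J''}\le D2^{-N(\frac12-\frac1s)}+1$. Summing over the classes \eqref{eq:classes} and taking the supremum over $F$, we get
$$D\le C2^{\frac{4N}{L\kappa'}}\big(D2^{-N(\frac12-\frac1s)}+N\big),$$
with $C$ independent of $N$ and $X$. By \eqref{eq:L}, the coefficient of $D$ on the right is at most $\frac12$ for some $N\lesssim1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:crit}(a)]
After parabolic rescaling, $F$ has spectrum in $\{(\xi,\xi^2+v):\;\xi\in X,\;|v|\le1\}$. For each $t'$, the function
$$F^{t'}(x,t)=\iint\widehat F(\xi,\xi^2+v)e(\xi x+\xi^2t+vt')\,d\xi dv$$
is a solution, and $F^{t'}(\cdot,t')=F(\cdot,t')$. We have $\partial_{t'}F^{t'}=\widetilde F^{t'}$, where $\widetilde F$ is obtained from $F$ through the multiplier $2\pi iv$. Note that $\|\widetilde F_\theta\|_p\lesssim\|F_\theta\|_p$.

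On a unit interval of frequencies, the multiplier $e(\xi^2t)$ acts on $L^p(\R)$ with norm $O((1+|t|)^2)$. Since $\psi(t)\sim(1+|t|)^{-4}$, we get $\|F_\theta^{t'}\|\lesssim\|F_\theta(\cdot,t')\|_{L^p(\R)}$ for $t'\in[0,1]$. Each leaf consists of $O(1)$ unit intervals, so Theorem \ref{thm:sol} gives
$$\|F^{t'}\|_{L^p(\R\times[0,1])}\lesssim\Big(\sum_\theta\|F_\theta(\cdot,t')\|_p^2\Big)^{1/2},\qquad t'\in[0,1].$$
The same holds for $\widetilde F$. For $t\in[0,1]$ we have $|F|\le\int_0^1(|F^{t'}|+|\widetilde F^{t'}|)\,dt'$. Thus
$$\int_{\R\times[0,1]}|F|^p\lesssim\int_0^1\Big(\sum_\theta\|F_\theta(\cdot,t')\|_p^2+\|\widetilde F_\theta(\cdot,t')\|_p^2\Big)^{p/2}dt'.$$
We sum over the integer translates of the strip and use Minkowski's inequality.
\end{proof}

It remains to check that AD-regular collections satisfy the criterion. We use the additive energy bound of Dyatlov and Zahl \cite[Proposition 6.23]{DZ}, in the form stated and refined in \cite{CT}. Let $0<\alpha<1$. Let $\mu$ be a measure on a closed set $Y\subset[0,1]$ such that, for $r_0\le r\le1$, we have $\mu(B(x,r))\le Cr^\alpha$ for all $x$ and $\mu(B(x,r))\ge C^{-1}r^\alpha$ for $x\in Y$. Then there is $\beta=\beta(\alpha,C)>0$ such that
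\begin{equation}\label{eq:DZ}
\mu^4\{|x_1+x_2-x_3-x_4|\le r\}\lesssim_{\alpha,C}r^{\alpha+\beta},\qquad r_0\le r<1.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Constants now depend on $\alpha$ and $C_{AD}$. Let $E$ be the set of centers of $\I$, and let $Z\subset E$ be $r$-separated, with diameter at most $Lr$. Since $E$ is $R^{-1/2}$-separated, in estimating $\Lambda_p(E,L)$ we may assume $R^{-1/2}\le r\le Lr\le2$. Regularity gives $\#Z\lesssim L^\alpha$.

Cut the closure of $\cup_{I\in\I}I$ at the gaps longer than $Lr$, and let $Y$ be the piece containing $Z$. Since $\alpha<1$, its diameter is $O(Lr)$. After rescaling $Y$ into $[0,1]$, normalized Lebesgue measure on it satisfies the hypothesis of \eqref{eq:DZ} with $r_0\sim1/L$. So $Z$ has $O(L^{3\alpha-\beta})$ quadruples with $|\zeta_1+\zeta_2-\zeta_3-\zeta_4|\le r$. The number of such quadruples in a subset $Z'\subset Z$ is therefore
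$$\lesssim\min\big((\#Z')^3,L^{3\alpha-\beta}\big)\le(\#Z')^2L^{\alpha-\beta/3}.$$
We may assume $\beta<\alpha$. The coefficients with $|a_\zeta|\le\|a\|_2/\#Z$ contribute at most $\|a\|_2$ to the exponential sum. We split the others into $O(\log2L)$ dyadic classes, and expand the fourth power against a Fej\'er kernel. This gives $\Lambda_4(E,L)^4\lesssim L^{\alpha-\beta/4}$. Since the sum is $O(L^{\alpha/2}\|a\|_2)$ everywhere,
$$\Lambda_p(E,L)^p\lesssim_pL^{\frac{\alpha(p-2)}2-\frac\beta4},\qquad p\ge4.$$
Put $p_*=2+\frac4\alpha+\frac\beta{4\alpha}>6$. The hypothesis of Theorem \ref{thm:crit}(a) holds at $p_*$ with $\eta=\beta/8$, and so $\Dec_{p_*}(E)\lesssim1$.

The other exponents follow by interpolation. We may assume $R\ge4$. Choose $\varphi_\theta$ with $\|\varphi_\theta\|_1\lesssim1$, such that $\widehat{\varphi_\theta}$ equals $1$ on $\theta$ and is supported in the concentric cap associated with $R/4$. These larger caps split into $O(1)$ disjoint families. So the operator $(G_\theta)\mapsto\sum_\theta G_\theta*\varphi_\theta$ maps $\ell^2L^p$ to $L^p$ with norm $O(1)$ when $p=2$ and $p=p_*$, and with norm $O((\#\I)^{1/2})$ when $p=\infty$. The Riesz--Thorin theorem finishes the proof.
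\end{proof}

\end{document}
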